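\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newcommand{\El}{\mathcal L}
\newcommand{\emm}{\mathcal M}
\newcommand{\enn}{\mathcal N}
\newcommand{\Aa}{\mathcal A}
\newcommand{\bee}{\mathcal B}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\ca}{\curvearrowright}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\HZ}{\mathbb H_{\mathbb Z}}
\newcommand{\ee}{\mathrm e}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}

\begin{document}
\title{Amplifications of Valette's property (T) factors\\ and the groups that generate them}
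\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chifan, Das, Houdayer and Khan proved that $\El(G)$ has trivial fundamental group when $G$ is a finite product of Valette's property (T) groups $G_n=\mathbb Z^{4(n+1)}\rtimes\Sp(n,1)_{\mathbb Z}$, $n\geq2$. We show that no amplification $\El(G)^t$ with $t\neq1$ is the von Neumann algebra of any group, and that only finitely many groups have the same factor as $G$. For $G=G_n$ with $n\geq 3$ there are exactly four. Thus these arithmetic groups violate Connes' rigidity conjecture, although each has finite index in a stably W$^*$-superrigid group.
\end{abstract}

\section{Introduction}

Murray and von Neumann attached to a II$_1$ factor $\emm$ its amplifications $\emm^t$, $t>0$, and its fundamental group $\mathcal F(\emm)=\{t:\emm^t\cong\emm\}$ \cite{MvN43}. Connes showed that $\mathcal F(\El(G))$ is countable when $G$ is icc with property (T) \cite{Co80}. He asked for its computation, and conjectured that $\El(G)$ determines $G$ \cite{Co82,Co94}. Popa merged these problems into one conjecture \cite[Section 3]{Po06}. It predicts in particular that such a group is \emph{stably W$^*$-superrigid}: if $\El(G)^t\cong\El(H)$ for a countable group $H$, then $t=1$ and $H\cong G$.

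The first fundamental groups of property (T) factors were computed by Chifan, Das, Houdayer and Khan \cite{CDHK20}. Stable W$^*$-superrigidity was then established for wreath-like products \cite{CIOS21,CIOS23}, and recently for property (T) lattices in semisimple groups over local fields of characteristic zero \cite{OAI26b}. In the other direction, Connes' conjecture fails in general \cite{OAI26a,Zh26}, and Suzuki found twisted group factors with property (T) and nontrivial fundamental group \cite{Su26}. None of these later results covers the first class of examples in \cite{CDHK20}, which is the subject of this article.

That class comes from a construction of Valette \cite{Va04}. Let $\HZ=\mathbb Z[\bi,\bj,\bk]$ be the ring of integer quaternions. For $n\geq2$ put $\La_n=\Sp(n,1)_{\mathbb Z}$ and $G_n=\HZ^{n+1}\rtimes\La_n$, and let $\mathscr V$ be the class of finite products of these groups. By \cite[Theorem A]{CDHK20}, if $G,H\in\mathscr V$ and $\El(G)^t\cong\El(H)$, then $t=1$ and $G\cong H$. We remove every assumption on $H$. We work in a slightly larger class $\mathscr W$ of groups $D\rtimes\La$, with $D$ free abelian, that are commensurable with groups in $\mathscr V$ (see Section \ref{classW}).

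\begin{thma}
Let $G=D\rtimes\La\in\mathscr W$, let $H$ be any countable group and let $t>0$. If $\El(G)^t\cong\El(H)$, then $t=1$ and $H$ is an extension $1\to D\to H\to\La\to1$ inducing the given action of $\La$ on $D$.
\end{thma}

The extension need not split. Each imaginary quaternion $b\in\HZ$ defines a $\La_n$-invariant alternating form on $\HZ^{n+1}$. The obstruction to an invariant quadratic refinement of this form defines an extension $G_n^b$, with $G_n^0=G_n$ (see Section \ref{theta}). For $n\geq 3$ these extensions account for all the ambiguity.

\begin{thmb}
Let $n\geq3$, let $H$ be any countable group and let $t>0$. Then $\El(G_n)^t\cong\El(H)$ if and only if $t=1$ and $H$ is isomorphic to one of
$$G_n,\qquad G_n^{\bi},\qquad G_n^{\bi+\bj},\qquad G_n^{\bi+\bj+\bk}.$$
These four groups are pairwise non-isomorphic. For $n=2$ the four groups still have the same factor, and $G_2^{\bi}\not\cong G_2$.
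\end{thmb}

\begin{corc}
For every $G\in\mathscr V$ the following hold.
\begin{itemize}
\item[$(\rm i)$] The groups $H$ such that $\El(H)$ is stably isomorphic to $\El(G)$ form finitely many isomorphism classes, and at least two.
\item[$(\rm ii)$] $G$ has finite index in a stably W$^*$-superrigid icc group with property (T).
\end{itemize}
\end{corc}

We first combine the Popa--Vaes dichotomy \cite{PV12} with the comultiplication of $\El(H)$, following the strategy of \cite{IPV10,Io12,DHI16}. This produces an action by automorphisms of a compact abelian group which is stably orbit equivalent to $\La\ca\widehat D$. The orbit equivalence superrigidity theorems of \cite{Fu99,PV11} concern higher rank groups, and the rigidity results for $\Sp(n,1)$ discussed in \cite{BFS13} assume integrability. The main new step, Theorem \ref{oe}, replaces them with a direct argument: the invariant quadratic form forces the orbit equivalence to be affine. Comparing a cocycle at nearby points is an idea used in \cite{Io11,PV11}. The isomorphisms in Theorem B come from the classical factors of automorphy of line bundles on tori \cite{Mu70}.

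We do not determine the exact number of groups sharing the factor $\El(G_2)$. We also leave open whether $\mathcal F(\El(G))$ is trivial for every icc property (T) group $G$.

\section{Preliminaries}

\subsection{Notations and Terminology}
We write $\ee(s)=\exp(2\pi is)$. The canonical unitaries of $\El(H)$ are $\lambda_k$, $k\in H$, and $\Delta(\lambda_k)=\lambda_k\otimes\lambda_k$ is the comultiplication. For $S\subset H$, $P_S$ is the orthogonal projection of $\ell^2H$ onto $\ell^2S$, and $C_H(S)$ is the centralizer. Identities between measurable maps hold almost everywhere. A countable group acting by automorphisms on a compact abelian group $Y$ is ergodic exactly when it has no finite orbit on $\widehat Y\setminus\{0\}$. In that case it is also ergodic on every power of $Y$.

\subsection{Popa's Intertwining Techniques}
Let $\mathcal P,\mathcal Q$ be subalgebras of a tracial von Neumann algebra $\emm$, and let $\mathcal G$ be a group of unitaries generating $\mathcal P$. We write $\mathcal P\prec\mathcal Q$ if there is no sequence $u_j\in\mathcal G$ with $\|E_{\mathcal Q}(xu_jy)\|_2\to0$ for all $x,y\in\emm$. For unital subalgebras, this is equivalent to the existence of a nonzero $\mathcal P$-central vector in $L^2\langle\emm,e_{\mathcal Q}\rangle$. It is also equivalent to the existence of a nonzero $\mathcal P$-$\mathcal Q$-subbimodule of $L^2(\emm)$ of finite right dimension \cite{Po03}. We use the following standard facts.
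\begin{itemize}
\item[(a)] If $\mathcal P\prec\mathcal Q$, then $\mathcal Q'\cap\emm\prec\mathcal P'\cap\emm$ \cite[Lemma 3.5]{Va07}.
\item[(b)] Cartan subalgebras $\mathcal P\prec\mathcal Q$ of a II$_1$ factor are unitarily conjugate \cite[Theorem A.1]{Po01}.
\item[(c)] If $\mathcal P$ is a property (T) factor which is amenable relative to $\mathcal Q$, then $\mathcal P\prec\mathcal Q$.
\item[(d)] Let $\emm=\mathcal Q\rtimes\La$, and suppose that the normalizer of $\mathcal P\subset p\emm p$ has trivial relative commutant. If $\mathcal P\prec\mathcal Q\rtimes\Sigma_i$ for finitely many normal subgroups $\Sigma_i$, then $\mathcal P\prec\mathcal Q\rtimes\bigcap_i\Sigma_i$ \cite[Lemmas 2.4 and 2.8]{DHI16}.
\end{itemize}

\begin{theorem}[{\cite[Theorem 1.4]{PV12}}]\label{pv}
Let $\La$ be a weakly amenable bi-exact group, for instance a group commensurable with a lattice in $\Sp(n,1)$. Let $\La\ca\mathcal Q$ be trace preserving and let $\mathcal P\subset p(\mathcal Q\rtimes\La)p$ be amenable. Then either $\mathcal P\prec\mathcal Q$, or the normalizer of $\mathcal P$ generates an algebra amenable relative to $\mathcal Q$.
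\end{theorem}

\subsection{Locally Affine Maps}
Let $T$ be a measurable map from $U\subset\mathbb R^m$ to a finite dimensional real vector space. We say that $T$ is \emph{affine at} $x$ if $x$ is a density point of $\{T=L\}$ for some affine map $L$. The linear part of $L$ is then the approximate derivative $dT(x)$. If $T$ and $T'$ are affine at $x$ and $Tx$ respectively, and $dT(x)$ is invertible, then $T'\circ T$ is affine at $x$ and the chain rule holds.

\begin{lemma}\label{affine}
\begin{itemize}
\item[$(\rm i)$] If $\mathcal E\subset\mathbb R^m\times\mathbb R^m$ has positive measure, there are affinely independent points $x_0,\dots,x_m$ such that $\{x:(x,x_j)\in\mathcal E\text{ for all }j\}$ has positive measure.
\item[$(\rm ii)$] Let $h$ be a nondegenerate quadratic form on $\mathbb R^m$ and let $T:U\to\mathbb R^m$ be measurable. If $h(Tx-Tx')=h(x-x')$ for a set of pairs of positive measure, then $T$ agrees with an affine map on a set of positive measure.
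\end{itemize}
\end{lemma}

\begin{proof}
(i) By Fubini's theorem, the set of $(x,x_0,\dots,x_m)$ with all $(x,x_j)\in\mathcal E$ has positive measure. Almost every tuple is affinely independent.

(ii) Choose $x_0,\dots,x_m$ as in (i) and subtract the equations for $x_j$ and $x_0$. On a set of positive measure we get
$$\langle Tx,Tx_j-Tx_0\rangle=\langle x,x_j-x_0\rangle+\text{const}_j,\qquad 1\leq j\leq m.$$
The right-hand sides define an invertible affine map. Hence the vectors $Tx_j-Tx_0$ are independent, and we can solve for $Tx$.
\end{proof}

\section{A Distinguished Class of Property (T) Groups}

\subsection{Class $\mathscr W$}\label{classW}
Equip $V_n=\mathbb H^{n+1}$ with the Hermitian form $(v|w)=v^*Jw$, where $J=\operatorname{Diag}(1,\dots,1,-1)$. Its real part $\langle\cdot,\cdot\rangle$ is preserved by $\Sp(n,1)$, acting on the left, and by the unit quaternions $\Sp(1)$, acting on the right. Class $\mathscr W$ consists of the products $G=\prod_{i=1}^k(D_i\rtimes\La^{(i)})$, where:
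\begin{itemize}
\item $n_i\geq2$, and $D_i\subset V_{n_i}$ is a lattice commensurable with $\HZ^{n_i+1}$;
\item $\La^{(i)}\leqslant\Sp(n_i,1)\Sp(1)\subset\GL(V_{n_i})$ preserves $D_i$ and is commensurable with $\La_{n_i}$.
\end{itemize}
We write $G=D\rtimes\La$ and
$$V=\bigoplus_iV_{n_i},\qquad h(v)=\langle v,v\rangle,\qquad \bG=\prod_i\Sp(n_i,1),\qquad\La^0=\La\cap\bG.$$
Thus $\La^0$ is a lattice in $\bG$ of finite index in $\La$. Let $E\subset V$ be the dual lattice of $D$, so that $X=V/E$ is the dual group of $D$. The action $\La\ca X$ is free and weakly mixing. Hence $\El(G)=L^\infty(X)\rtimes\La$ is a II$_1$ factor with Cartan subalgebra $L^\infty(X)$. It has property (T), since $G$ is commensurable with a group in $\mathscr V$ \cite{Va04,CDHK20}.

We use two classical facts \cite{Zi84}. The first follows from Borel's density theorem, because a linear group preserving a probability measure is precompact on the span of its support.
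\begin{equation}\label{borel}
\parbox{0.85\textwidth}{In a finite dimensional representation of $\bG$ without invariant vectors, $\delta_0$ is the only $\La^0$-invariant probability measure.}
\end{equation}
The second concerns an ergodic probability measure preserving action $\La^0\ca(Z,\mu)$. Fix a fundamental domain $\mathfrak F$ for $\La^0\backslash\bG$, with normalized Haar measure. Then $\bG$ acts ergodically on $\widetilde Z=\La^0\backslash(Z\times\bG)\cong Z\times\mathfrak F$ by right translations. When $k=1$, Moore's theorem says that every closed noncompact subgroup $\bS'\leqslant \bG$ is ergodic on $\widetilde Z$. Equivalently, $\La^0$ is ergodic on $Z\times\bG/\bS'$.

Let $\Omega\subset V$ be the set of vectors all of whose components $\zeta_i\in V_{n_i}$ satisfy $h(\zeta_i)=1$. Then $\Omega=\bG\zeta_0\cong\bG/\bS$, where $\bS=\prod_i\Sp(n_i-1,1)$. Let $\nu$ be the image in $\Omega$ of the measure on $\mathfrak F$.

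\begin{lemma}\label{strong}
Let $f_j:Z\times\Omega\to\mathbb R$ be measurable, with $(\mu\times\nu)\{f_j\circ\g\neq f_j\}\to0$ for every $\g\in\La^0$. Then there are constants $c_j$ such that $(\mu\times\nu)\{f_j=c_j\}\to1$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are Borel sets $I_j\subset\mathbb R$ such that the measure of $A_j=f_j^{-1}(I_j)$ stays away from $0$ and $1$. Put
$$\widetilde A_j=\{(z,g)\in Z\times\mathfrak F:(z,g\zeta_0)\in A_j\}.$$
For $s\in\bS$, the translate of $(z,g)$ by $s$ is $(\g z,\g gs)$, where $\g\in\La^0$ is determined by $\g gs\in\mathfrak F$. This translate lies in $\widetilde A_j$ exactly when $\g(z,g\zeta_0)\in A_j$. So the sets $\widetilde A_j$ are asymptotically invariant under each $s\in\bS$.

By \cite{Cow79,CHH88}, if a unitary representation of $\Sp(n_i,1)$ has no invariant vectors, then one of its tensor powers is weakly contained in the regular representation. Such a representation has no almost invariant vectors for a discrete nonabelian free subgroup of $\Sp(n_i-1,1)$. Therefore $1_{\widetilde A_j}$ approaches the space of $\Sp(n_i,1)$-invariant vectors, for each $i$. The projections onto these spaces commute, and their product is the projection onto the constants. This is a contradiction.
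\end{proof}

\subsection{The Extensions $G_n^b$}\label{theta}
In this subsection $G=G_n$, so $E=D=\HZ^{n+1}$ and $\La=\La_n$. We identify $V/D$ with $\operatorname{Hom}(D,\mathbb T)$. The central element $-1\in\La$ acts on $V$ by $-1$, so $H^j(\La,V)=0$ for all $j$, and $H^2(\La,D)\cong H^1(\La,V/D)$. The extension corresponding to a cocycle $\beta\in Z^1(\La,V/D)$ is
$$G[\beta]=\{(v,\g)\in V\rtimes\La: v+D=\beta_\g\}.$$

By Borel density and Schur's lemma, the $\La$-invariant alternating forms on $V$ are the forms $\omega_b(v,w)=\langle vb,w\rangle$ with $b\in\operatorname{Im}\mathbb H$. Such a form is integral on $D$ exactly when $b\in\operatorname{Im}\HZ$. In that case a \emph{refinement} of $\omega_b$ is a map $\chi:D\to\mathbb T$ such that
$$\chi(d+d')=(-1)^{\omega_b(d,d')}\chi(d)\chi(d').$$
Refinements exist, and any two differ by a character. So $\beta_\g=(\chi\circ\g^{-1})/\chi$ is a cocycle, and its class $o(b)\in H^1(\La,V/D)$ does not depend on $\chi$. This class vanishes exactly when there is an invariant refinement. The map $o$ is a homomorphism which vanishes on $2\operatorname{Im}\HZ$. We put $G_n^b=G[\beta]$.

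\begin{lemma}\label{four}
If $n\geq3$, then $G_n^b\cong G_n^{b'}$ if and only if $b$ and $b'$ have the same number of odd coordinates. Moreover, $G_2^{\bi}\not\cong G_2$.
\end{lemma}

\begin{proof}
Suppose that $\omega_b$ has an invariant refinement $\chi$. Invariance under $-1$ gives $\chi^2=1$. Let $\epsilon_1,\dots,\epsilon_{n+1}$ be the standard basis. Invariance under monomial matrices gives signs $\sigma,\sigma'$ with $\chi(\epsilon_ju)=\sigma$ for $j\leq n$ and $\chi(\epsilon_{n+1}u)=\sigma'$, for all units $u\in\HZ$.

For $u\in\{\bi,\bj,\bk\}$ let $b_u$ be the corresponding coordinate of $b$. The matrix $\left(\begin{smallmatrix}1+u&1\\1&1-u\end{smallmatrix}\right)$, placed in the coordinates $1$ and $n+1$, belongs to $\La$. It sends $\epsilon_1$ to $\epsilon_1+\epsilon_1u+\epsilon_{n+1}$, so $\sigma=(-1)^{b_u}\sigma'$. The three coordinates of $b$ therefore have the same parity, and in particular $o(\bi)\neq0$.

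If $n\geq3$, put $r=\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_{n+1}$. The reflection $v\mapsto v-r(r|v)$ lies in $\La$ and sends $\epsilon_1$ to $-\epsilon_2-\epsilon_3-\epsilon_{n+1}$. Thus $\sigma=\sigma'$, and we conclude that $\ker o=2\operatorname{Im}\HZ$.

An abelian normal subgroup of $G_n^b$ maps into $\{\pm1\}\subset\La$. If it contained a lift of $-1$, it would contain $2D$ and would not be abelian. So $D$ is the largest abelian normal subgroup, and $G_n^b\cong G_n$ only if $o(b)=0$.

More generally, $G_n^b\cong G_n^{b'}$ exactly when some $T\in\GL(D)$ normalizing $\La$ carries $o(b)$ to $o(b')$. Such a $T$ normalizes $\Sp(n,1)$, whose automorphisms are inner, so $T\in\Sp(n,1)\Sp(1)$. It therefore acts on the forms $\omega_b$ by a rotation preserving $\operatorname{Im}\HZ$, that is, by a signed permutation of the coordinates. Entrywise conjugations by $1+\bi$ and $1+\bj$ generate all permutations of the coordinates, up to sign. The lemma follows.
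\end{proof}

\section{Amplifications of Factors Arising from Class $\mathscr W$}

Throughout this section $G=D\rtimes\La\in\mathscr W$. Until Theorem \ref{cartan} we assume that $\emm=\El(G)^t=\El(H)$, so that $H$ is icc. We let $\Aa\subset\emm$ be the amplification of the Cartan subalgebra $L^\infty(X)$, and $N$ the amenable radical of $H$. Our first goal is to show that $\Aa$ comes from a subgroup of $H$.

\begin{lemma}\label{locate}
We have $\El(N)\prec\Aa$ and $\Delta(\Aa)\prec\emm\bar\otimes\Aa$.
\end{lemma}

\begin{proof}
Realize $\emm$ as a corner of $\bee\rtimes\La$, where $\bee=L^\infty(X)\otimes M_l(\mathbb C)$. Put $\bee_i=\bee\rtimes\prod_{j\neq i}\La^{(j)}$. Since $\La^{(i)}$ is infinite, $\emm\nprec\bee_i$. So there are $k_j\in H$ with $\|E_{\bee_i}(x\lambda_{k_j}y)\|_2\to0$ for all $x,y$. The unitaries $\Delta(\lambda_{k_j})$ then show that $\Delta(\emm)\nprec\emm\bar\otimes\bee_i$.

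The algebra generated by the normalizer of $\Delta(\Aa)$ contains the property (T) factor $\Delta(\emm)$, which has trivial relative commutant. Theorem \ref{pv} and (c) give $\Delta(\Aa)\prec\emm\bar\otimes\bee_i$ for every $i$. By (d), $\Delta(\Aa)\prec\emm\bar\otimes\bee$, and hence $\Delta(\Aa)\prec\emm\bar\otimes\Aa$. The same argument applies to the regular amenable subalgebra $\El(N)\subset\emm$.
\end{proof}

\begin{lemma}\label{irs}
If $g\in H$ and $\Aa\prec\El(C_H(g))$, then $g\in N$.
\end{lemma}

\begin{proof}
For $\Sigma\leqslant H$, let $z_\Sigma$ be the projection of $\ell^2H$ onto the closed span of the $\Aa$-$\El(\Sigma)$-subbimodules of finite right dimension. Then $z_\Sigma\neq0$ exactly when $\Aa\prec\El(\Sigma)$. Since $\Aa$ is regular, $z_\Sigma$ belongs to the finite factor $\emm'$. Right translation by $k$ conjugates $z_\Sigma$ to $z_{k^{-1}\Sigma k}$. We claim that
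\begin{equation}\label{commute}
z_\Sigma z_{\Sigma'}=z_{\Sigma'}z_\Sigma\leq z_{\Sigma\cap\Sigma'}.
\end{equation}

Fix an invariant mean on the abelian group $\mathscr U(\Aa)$, and put $\Phi(T)=\int a^*Ta\,da$. For finite $F\subset H$, the operator $\Phi(P_{F\Sigma})$ lies in $\Aa'\cap\langle\emm,e_{\El(\Sigma)}\rangle$ and has finite trace. Hence $\Phi(P_{F\Sigma})\leq z_\Sigma$.

On the other hand, let $z$ be a projection of finite trace in this relative commutant, and let $\xi$ be a right bounded vector in its range. Then
$$\sup_{a\in\mathscr U(\Aa)}\|(1-P_{F\Sigma})a\xi\|\leq C_\xi\|(1-P_{F\Sigma})z\|_{2,\operatorname{Tr}}\longrightarrow0\quad\text{as }F\uparrow H.$$
Such vectors span a dense subspace of the range of $z_\Sigma$. Combining the two observations,
$$\int\|P_{F\Sigma}a\xi-az_\Sigma\xi\|^2da\longrightarrow0\qquad\text{for every }\xi\in\ell^2H.$$
Thus $\Phi(P_{F\Sigma}P_{F\Sigma'})\to z_\Sigma z_{\Sigma'}$ weakly. The projections $P_{F\Sigma}$ and $P_{F\Sigma'}$ commute, and $F\Sigma\cap F\Sigma'$ is a finite union of left cosets of $\Sigma\cap\Sigma'$. This proves \eqref{commute}.

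The joint distribution of the commuting projections $z_{C_H(g)}$, $g\in H$, under the trace of $\emm'$ defines a random subset $R\subset H$. Its law is invariant under conjugation. Suppose that a finite set $F$ is contained in $R$ with positive probability. Then $\Aa\prec\El(C_H(F))$ by \eqref{commute}, and so $\El(\langle F\rangle)\prec\Aa$ by (a). Hence $\El(\langle F\rangle)$ has a type I direct summand, and $\langle F\rangle$ is amenable.

Therefore $\langle R\rangle$ is an amenable invariant random subgroup. Such a subgroup lies almost surely in the amenable radical \cite{BDL16}. The element $g$ of the statement belongs to $R$ with positive probability, so $g\in N$.
\end{proof}

\begin{theorem}\label{cartan}
There is an abelian normal subgroup $B\lhd H$ such that $\El(B)$ is unitarily conjugate to $\Aa$.
\end{theorem}

\begin{proof}
Put $\mathcal C=\Delta(\Aa)'\cap(\emm\bar\otimes\emm)$. By Lemma \ref{locate} and (a), $1\otimes\Aa\prec\mathcal C$.

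As a $\Delta(\emm)$-bimodule, $\ell^2(H\times H)$ splits according to the conjugacy class of $lk^{-1}$, for $(k,l)\in H\times H$. The summand for the class of $g$ is isomorphic to $L^2\langle\emm,e_{\El(C_H(g))}\rangle$. By Lemma \ref{irs}, it has no nonzero $\Aa$-central vector unless $g\in N$. Hence $\mathcal C\subset\El(K)$, where $K=\{(k,l):lk^{-1}\in N\}$. Every double translate of $K$ meets $\{e\}\times H$ in a single coset of $N$. So $1\otimes\Aa\prec\El(K)$ implies $\Aa\prec\El(N)$.

Since $\El(N)\prec\Aa$, the algebra $\El(N)$ has a type I summand. It is regular in the factor $\emm$, so it is of type I. Hence $N$ is virtually abelian \cite{Ka69}. Let $B$ be the set of elements of $N$ with finite conjugacy class in $N$. This is a normal subgroup of $H$ of finite index in $N$, and its center has finite index in it. By Schur's theorem $[B,B]$ is finite, hence trivial since $H$ is icc.

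Suppose that $g\in H$ centralizes a finite index subgroup of $B$. Then $\Aa\prec\El(C_H(g))$, so $g\in N$ by Lemma \ref{irs}, and therefore $g\in B$. Thus $\El(B)$ is a Cartan subalgebra, and (b) applies.
\end{proof}

The next result classifies the actions that can arise in this way. Let $\Gamma=E\rtimes\La$ act on $V$ by affine maps, and normalize Lebesgue measure so that $X=V/E$ has measure $1$. The $t$-amplification of the orbit equivalence relation of $\La\ca X$ is the restriction of the relation of $\Gamma\ca V$ to a set of measure $t$.

\begin{theorem}\label{oe}
Let a countable group $Q$ act freely and ergodically by automorphisms on a compact metrizable abelian group $Y$. Let $U\subset V$ have measure $t$. Let $a:Y\to U$ be an isomorphism of normalized measure spaces such that $a(Qy)=\Gamma a(y)\cap U$.

Then $t=1$. Moreover, there are isomorphisms $\rho:Q\to\La$ and $\Theta_0:Y\to X$ of topological groups, and a $\La$-fixed point $x_*\in X$, such that $\Theta=\Theta_0+x_*$ satisfies
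$$\Theta(gy)=\rho(g)\Theta(y)\qquad\text{and}\qquad\Theta(y)\in\La(a(y)+E).$$
\end{theorem}

\begin{proof}
Define the cocycle $\alpha:Q\times Y\to\Gamma$ by $a(gy)=\alpha(g,y)a(y)$, and let $\bar\alpha(g,y)\in\La$ be its linear part. Choose a measurable map $p:X\to Y$ with $a(p(x))\in\Gamma x$. It is nonsingular, and $p(\g x)=w(\g,x)p(x)$ for a cocycle $w:\La\times X\to Q$. Let $\La$ act on $Z=X\times Y$ by $\g(x,y)=(\g x,w(\g,x)y)$.

\begin{claim}
The action $\La^0\ca Z$ is ergodic.
\end{claim}

\noindent\emph{Proof of Claim 1.} Let $f\in L^\infty(Z)$ be $\La^0$-invariant, with Fourier coefficients $\hat f(x,b)$, $b\in\widehat Y$. The function
$$(x,b)\longmapsto\sum_{\g\in\La^0\backslash\La}|\hat f(\g x,w(\g,x)b)|^2$$
is $\La$-invariant. It therefore equals $f_0(p(x),b)$ for a $Q$-invariant function $f_0$ on $Y\times\widehat Y$, and $\sum_bf_0(\cdot,b)$ is bounded. So $b\mapsto\int f_0(y,b)\,dy$ is summable and $Q$-invariant, and it vanishes for $b\neq0$. Thus $f$ depends only on $x$, and hence is constant. \hfill$\blacksquare$

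\begin{claim}
For a set of $(y,y',s)\in Y^3$ of positive measure, we have
$$h(a(y+s)-a(y))=h(a(y'+s)-a(y')).$$
\end{claim}

\noindent\emph{Proof of Claim 2.} For $r\in(0,\infty)^k$ and $\zeta\in\Omega$, write $r\zeta=(r_i\zeta_i)_i\in V$. Put
$$s=s_r(x,\zeta)=p(x+r\zeta)-p(x),\qquad f_r(x,y,\zeta)=h(a(y+s)-a(y)).$$
Fix $\g\in\La^0$ and write $g=w(\g,x)$. If $w(\g,x+r\zeta)=g$, then $s_r(\g x,\g\zeta)=gs$, because $Q$ acts by automorphisms. If moreover $\alpha(g,y+s)=\alpha(g,y)$, then $f_r(\g x,gy,\g\zeta)=f_r(x,y,\zeta)$, because $\bar\alpha(g,y)$ preserves $h$.

Translation is continuous in measure on $X$ and on $Y$. So, as $r\to0$, we have $s\to0$ in probability, and both conditions hold with probability tending to $1$. By Lemma \ref{strong}, for all small $r$ the function $f_r$ equals a constant with probability greater than $3/4$. For independent $y,y'$ we then have $f_r(x,y,\zeta)=f_r(x,y',\zeta)$ with probability greater than $1/2$.

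Now choose $r$ uniformly in a small box. The law of $r\zeta$ is absolutely continuous on $V$, and hence the law of $s$ is absolutely continuous on $Y$. The claim follows. \hfill$\blacksquare$

\medskip
For $u\in Y$, define the measure preserving transformation $T_u$ of $U$ by $T_u(a(y))=a(y+u)$.

\begin{claim}
There are a measurable map $\varphi:Y\to\GL(V)$ and a homomorphism $\rho:Q\to\GL(V)$ with the following properties. For almost all $y,y'$, the map $T_{y'-y}$ is affine at $a(y)$ with derivative $\varphi(y')\varphi(y)^{-1}$. Moreover,
\begin{equation}\label{untwist}
\bar\alpha(g,y)=\varphi(gy)\rho(g)\varphi(y)^{-1}.
\end{equation}
\end{claim}

\noindent\emph{Proof of Claim 3.} By Claim 2 and Lemma \ref{affine}(ii), the set of $(y,y')$ such that $T_{y'-y}$ is affine at $a(y)$ has positive measure. The derivative $d(y',y)$ is invertible there, since $T_{y'-y}$ preserves measure.

The transformation $aga^{-1}$ of $U$ is affine at almost every point, and it conjugates $T_u$ to $T_{gu}$. So the above set is $Q$-invariant, hence conull. The chain rule gives
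$$d(y'',y')d(y',y)=d(y'',y),\qquad d(gy',gy)=\bar\alpha(g,y')d(y',y)\bar\alpha(g,y)^{-1}.$$
By the first identity, $d(y',y)=\varphi(y')\varphi(y)^{-1}$ for some $\varphi$. By the second, $\varphi(gy)^{-1}\bar\alpha(g,y)\varphi(y)$ does not depend on $y$. We call it $\rho(g)$. \hfill$\blacksquare$

\medskip
Choose $y_0\in Y$ uniformly and $\xi$ uniformly in the Euclidean ball of radius $\varepsilon$ in $V$. Condition on $a(y_0)+\xi\in U$, an event whose probability tends to $1$ as $\varepsilon\to0$. Put
$$s=a^{-1}(a(y_0)+\xi)-y_0,\qquad\eta=\varphi(y_0)^{-1}\xi.$$
The law of $s$ is absolutely continuous, and $s\to0$ in probability. If $y$ is uniform and independent of $(s,\eta)$, then Claim 3, applied to $T_{y-y_0}$, gives
\begin{equation}\label{increment}
\mathbb P\big(a(y+s)=a(y)+\varphi(y)\eta\big)\longrightarrow1\qquad\text{as }\varepsilon\to0.
\end{equation}

\begin{claim}
The map $\varphi$ takes countably many values, outside a null set.
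\end{claim}

\noindent\emph{Proof of Claim 4.} Take independent copies $(s_1,\eta_1)$ and $(s_2,\eta_2)$ of $(s,\eta)$, and an independent uniform $y$. Use \eqref{increment} four times to compute $a(y+s_1+s_2)$ in two ways. For small $\varepsilon$, with positive probability,
$$\varphi(y)\eta_1+\varphi(y+s_1)\eta_2=\varphi(y)\eta_2+\varphi(y+s_2)\eta_1$$
and $\eta_j=\varphi(y)^{-1}(a(y+s_j)-a(y))$ for $j=1,2$. Regard $\varphi$ as a function on $U$. For a set of $(x,x_1,x_2)\in U^3$ of positive measure, we obtain
$$(\varphi(x_1)-\varphi(x))\varphi(x)^{-1}(x_2-x)=(\varphi(x_2)-\varphi(x))\varphi(x)^{-1}(x_1-x).$$
Fix a suitable $x$ and apply Lemma \ref{affine}(i) to the variable $x_2$. It follows that $\varphi(x_1)$ is an affine function of $x_1$ on a set of positive measure. By \eqref{untwist} and ergodicity, $\varphi$ is affine at almost every point of $U$.

Define $K(x)\in\operatorname{Hom}(V,\operatorname{End}V)$ by $K(x)\xi=(d\varphi(x)\xi)\varphi(x)^{-1}$. Differentiating \eqref{untwist} gives $K(a(gy))=\bar\alpha(g,y)\cdot K(a(y))$, for the natural action on $\operatorname{Hom}(V,\operatorname{End}V)$. So $K$ extends to a $\Gamma$-equivariant map on $V$, and this descends to a $\La$-equivariant map on $X$.

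The element $-1\in\bG$ acts by $-1$ on $\operatorname{Hom}(V,\operatorname{End}V)$. By \eqref{borel}, $K=0$. Thus almost every point is a density point of a level set of $\varphi$, and the claim follows. \hfill$\blacksquare$

\medskip
By \eqref{untwist} and Claim 4, $y\mapsto\La\varphi(y)$ is a $Q$-equivariant map to a countable set. It is constant by weak mixing. Multiplying $\varphi$ on the right by a constant, we may assume that $\varphi$, and hence $\rho$, takes values in $\La$. Then
$$\Theta(y)=\varphi(y)^{-1}a(y)+E\in X$$
satisfies $\Theta(gy)=\rho(g)\Theta(y)$.

As $\varepsilon\to0$, we have $\varphi(y+s)=\varphi(y)$ with probability tending to $1$. By \eqref{increment}, the same is true of the equality $\Theta(y+s)-\Theta(y)=\eta+E$. Therefore the set
$$\{(y,y',s)\in Y^3:\Theta(y+s)-\Theta(y)=\Theta(y'+s)-\Theta(y')\}$$
has positive measure. It is $Q$-invariant, so it is conull. Hence $\Theta=\Theta_0+x_*$, where $\Theta_0$ is a continuous homomorphism and $x_*$ is fixed by $\rho(Q)$.

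The image of $\Theta_0$ is a closed subgroup of positive measure in the connected group $X$, so $\Theta_0$ is onto. Let $s\in\ker\Theta_0$. Then $a(y+s)\in\Gamma a(y)$ for almost every $y$, so some $g\in Q$ satisfies $gy-y=s$ on a set of positive measure. Then $g$ fixes a subgroup of positive measure, and freeness gives $g=e$ and $s=0$.

Thus $\Theta$ is a measure preserving bijection. By its definition it locally multiplies measure by $t$, so $t=1$. Finally, $\Theta$ is an orbit equivalence between free actions and is $\rho$-equivariant. Hence $\rho:Q\to\La$ is bijective.
\end{proof}

\begin{proof}[\bf Proof of Theorem A]
Take $B$ from Theorem \ref{cartan}, and put $Q=H/B$ and $Y=\widehat B$. Since $\El(B)$ is a Cartan subalgebra of a factor, $Q\ca Y$ is free and ergodic. Its orbit equivalence relation is that of $\Aa\subset\emm$, so Theorem \ref{oe} applies. It gives $t=1$, an isomorphism $Q\cong\La$, and, dually to $\Theta_0$, an equivariant isomorphism $B\cong D$.
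\end{proof}

We record what the proof gives about the isomorphism itself. The map $\Theta$ differs from the given orbit equivalence by an element of the full group, and translation by $x_*$ is an automorphism of $\El(G)$. So, identifying $B$ with $D$ and $Q$ with $\La$, there is an isomorphism $\Psi:\El(H)\to L^\infty(X)\rtimes\La$ such that
\begin{equation}\label{graded}
\Psi(\lambda_d)=\ee(\langle d,\cdot\rangle)\ \text{ for }d\in D,\qquad\Psi(\lambda_k)\in L^\infty(X)\,u_{kD}\ \text{ for }k\in H.
\end{equation}
Here $u_\g$, $\g\in\La$, are the canonical unitaries of the crossed product.

\section{The Groups Sharing Their Factor with $G_n$}

In this section $G=G_n$, and we use the notation of Section \ref{theta}. We first translate \eqref{graded} into a functional equation.

\begin{lemma}\label{kappa}
An isomorphism as in \eqref{graded} exists for $H=G[\beta]$ if and only if there are measurable functions $\kappa_\g:V\to\mathbb T$ such that
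\begin{equation}\label{keq}
\kappa_{\g\g'}(x)=\kappa_\g(x)\kappa_{\g'}(\g^{-1}x),\qquad\kappa_\g(x+d)=\beta_\g(d)^{-1}\kappa_\g(x)\quad(d\in D).
\end{equation}
Such functions exist when $[\beta]=o(b)$ for some $b\in\operatorname{Im}\HZ$.
\end{lemma}

\begin{proof}
The correspondence is $\Psi(\lambda_{(v,\g)})=\ee(\langle v,\cdot\rangle)\kappa_\g\,u_\g$. The second equation in \eqref{keq} says that the coefficient of $u_\g$ is a function on $X$. The first says that this formula defines a representation of $G[\beta]$. The representation has the canonical trace and generates the crossed product, so it extends to an isomorphism.

If $[\beta]=o(b)$, then $\beta_\g=(\chi\circ\g^{-1})/\chi$ for a suitable refinement $\chi$ of $\omega_b$. The function $(d,x)\mapsto\chi(d)\ee(\omega_b(d,x)/2)$ is a cocycle for the translation action $D\ca V$. This action has a fundamental domain, so there is a measurable $F:V\to\mathbb T$ with
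$$F(x+d)=\chi(d)\ee(\omega_b(d,x)/2)F(x).$$
Then $\kappa_\g(x)=F(x)/F(\g^{-1}x)$ satisfies \eqref{keq}.
\end{proof}

For $n\geq3$ no other class occurs. The idea is to lift the translations of $V$ in a way compatible with $\kappa$, and to read off $b$ from their commutators.

\begin{theorem}\label{only}
If $n\geq3$ and \eqref{keq} has a solution, then $[\beta]=o(b)$ for some $b\in\operatorname{Im}\HZ$.
\end{theorem}

\begin{proof}
On $L^2(V)$ define $(\tau_\xi f)(x)=f(x+\xi)$ and the representation $(\pi_\g f)(x)=\kappa_\g(x)f(\g^{-1}x)$. Put
$$K_\g(x,\xi)=\kappa_\g(x)/\kappa_\g(x+\xi).$$
This is a cocycle for $\La\ca X\times V$, and it tends to $1$ in measure as $\xi\to0$. We have
\begin{equation}\label{conj}
\pi_\g\tau_\xi\pi_\g^{-1}=K_\g(\cdot,\g\xi)\,\tau_{\g\xi},\qquad\pi_\g\tau_d\pi_\g^{-1}=\beta_\g(\g d)\,\tau_{\g d}\quad(d\in D).
\end{equation}

\begin{claim}
There are $r_0>0$ and a measurable function $\psi:X\times V_0\to\mathbb T$, where $V_0=\{\xi:0<h(\xi)<r_0^2\}$, such that the operators $U_\xi=\psi(\cdot,\xi)\tau_\xi$ satisfy $\pi_\g U_\xi\pi_\g^{-1}=U_{\g\xi}$.
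\end{claim}

\noindent\emph{Proof of Claim 5.} For $r>0$, consider the Hilbert space of functions $f$ on $X\times\bG$ that are square integrable on $X\times\mathfrak F$ and satisfy
$$f(x,g)=K_\g(x,rg\zeta_0)f(\g^{-1}x,\g^{-1}g)\qquad(\g\in\La).$$
The stabilizer $\bS=\Sp(n-1,1)$ of $\zeta_0$ acts unitarily on it by right translation. Let $f_r$ be the element equal to $1$ on $X\times\mathfrak F$. For $g\in\mathfrak F$ and $s\in\bS$ we have $f_r(x,gs)=K_\g(x,rg\zeta_0)$, where $gs\in\g\mathfrak F$. The laws of these elements $\g$ are tight, uniformly for $s$ in a compact set. So the vectors $f_r$ are almost $\bS$-invariant as $r\to0$.

Since $n\geq3$, the group $\bS$ has property (T). Hence, for $r<r_0$, the projection of $f_r$ onto the invariant vectors is nonzero. It depends measurably on $r$, and its modulus is constant by Moore's theorem. After normalization, it defines $\psi(x,rg\zeta_0)$ with
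$$\psi(x,\xi)=K_\g(x,\xi)\psi(\g^{-1}x,\g^{-1}\xi).$$
Together with \eqref{conj}, this proves the claim. \hfill$\blacksquare$

\begin{claim}
There is a continuous projective representation $W$ of $V$ on $L^2(V)$ such that $W_\xi\tau_\xi^{-1}$ is multiplication by a $D$-periodic function, and $\pi_\g W_\xi\pi_\g^{-1}\in\mathbb TW_{\g\xi}$.
\end{claim}

\noindent\emph{Proof of Claim 6.} Let $\mathcal O$ be the open set of pairs $(\xi_1,\xi_2)$ that span a positive definite quaternionic plane and satisfy $\xi_1,\xi_2,\xi_1+\xi_2\in V_0$. The operator $U_{\xi_1}U_{\xi_2}U_{\xi_1+\xi_2}^{-1}$ is multiplication by a function of $x\in X$. By Claim 5, the resulting function on $X\times\mathcal O$ is $\La$-invariant.

The $\bG$-orbits in $\mathcal O$ are the level sets of the Gram matrix, and their stabilizers $\Sp(n-2,1)$ are noncompact. By Moore's theorem, the function does not depend on $x$. So in the projective unitary group, $U_{\xi_1}U_{\xi_2}=U_{\xi_1+\xi_2}$ almost everywhere on $\mathcal O$.

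Every point of $V_0$ is the first coordinate of a point of $\mathcal O$. Near such a point of $\mathcal O$, for each small $\xi$ and almost all $(\xi_1,\xi_2)$,
$$U_{\xi_1}^{-1}U_{\xi_1+\xi}=U_{\xi_2+\xi}U_{\xi_2}^{-1}.$$
Both sides therefore equal a constant $W_\xi$. The map $\xi\mapsto W_\xi$ is a measurable local homomorphism, so it extends to a continuous homomorphism on $V$. This homomorphism depends on the point of $V_0$ in a locally constant way, and $V_0$ is connected. So it does not depend on that point, and its equivariance follows from Claim 5. \hfill$\blacksquare$

\medskip
By \cite{Ba54}, for some real alternating form $\omega$ we can normalize $W$ to have the same multiplier as
$$W^0_\xi=\ee(\omega(\xi,\cdot)/2)\,\tau_\xi.$$
Claim 6 shows that $\omega$ is $\La$-invariant. The functions $W_\xi(W_\xi^0)^{-1}$ form a cocycle for the translation action of $V$ on itself, hence a coboundary. So there is a measurable $F:V\to\mathbb T$ with $FW_\xi F^{-1}=W^0_\xi$.

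For $d\in D$, put $S_d=\ee(-\omega(d,\cdot)/2)\tau_d$. Both $S_d$ and $F\tau_dF^{-1}$ commute with all $W^0_\xi$. Hence $F\tau_dF^{-1}=\chi(d)S_d$ for some $\chi(d)\in\mathbb T$. From $S_dS_{d'}=\ee(\omega(d,d')/2)S_{d+d'}$ we get
$$\chi(d+d')=\ee(\omega(d,d')/2)\chi(d)\chi(d').$$
By symmetry in $d$ and $d'$, the form $\omega$ is integral on $D$. Thus $\omega=\omega_b$ with $b\in\operatorname{Im}\HZ$, and $\chi$ is a refinement of $\omega_b$.

Write $(F\pi_\g F^{-1}f)(x)=\kappa'_\g(x)f(\g^{-1}x)$. By Claim 6, $\kappa'_\g(x+\xi)/\kappa'_\g(x)$ does not depend on $x$. So $\kappa'_\g$ is a scalar multiple of $\ee(\langle l_\g,\cdot\rangle)$, for a cocycle $l\in Z^1(\La,V)$. Conjugating the second identity in \eqref{conj} by $F$ gives
$$\beta_\g(d)=\frac{\chi(\g^{-1}d)}{\chi(d)}\,\ee(-\langle l_\g,d\rangle).$$
Since $H^1(\La,V)=0$, we conclude that $[\beta]=o(b)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem B]
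By Lemma \ref{kappa}, $\El(G_n^b)\cong\El(G_n)$ for all $b$ and all $n\geq2$. Conversely, let $n\geq3$ and $\El(G_n)^t\cong\El(H)$. By Theorem A, $t=1$ and $H=G[\beta]$ for some $\beta$, and there is an isomorphism as in \eqref{graded}. Lemma \ref{kappa} and Theorem \ref{only} give $H\cong G_n^b$ for some $b$. Lemma \ref{four} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Corollary C]
Recall that if $z$ is central in $\La$, then $z-1$ acts as zero on $H^2(\La,D)$.

(i) For $G=D\rtimes\La\in\mathscr V$ we have $-1\in\La$, so $H^2(\La,D)$ is killed by $2$. This group is finitely generated, because $\La$ is finitely presented, and so it is finite. Theorem A gives finiteness of the number of groups $H$. Replacing one factor $G_n$ of $G$ by $G_n^{\bi}$ does not change $\El(G)$. The new group does not split over its largest abelian normal subgroup, so it is not isomorphic to $G$.

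(ii) Put $\vartheta=(-1+\bi+\bj+\bk)/2$, a unit of order $3$ in the Hurwitz order $\HZ[\vartheta]$. Let $\La_n$ act on $\HZ[\vartheta]^{n+1}$ on the left, and let $\vartheta$ act on the right. Then
$$G_n^\sharp=\HZ[\vartheta]^{n+1}\rtimes(\La_n\times\langle\vartheta\rangle)$$
belongs to $\mathscr W$ and contains $G_n$ with finite index. Let $G^\sharp=D^\sharp\rtimes\La^\sharp$ be the product of these groups corresponding to $G$. The elements $-1$ and $\vartheta$, acting on all factors, are central in $\La^\sharp$. So $H^2(\La^\sharp,D^\sharp)$ is killed by $2$ and by $(\vartheta-1)(\vartheta^2-1)=3$, and hence vanishes. By Theorem A, $G^\sharp$ is stably W$^*$-superrigid.
\end{proof}

\end{document}
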